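\documentclass[12pt, onecolumn]{IEEEtran}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{cite}

\newtheorem{fact}{Fact}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title{Heavy Hitters in Insertion-Only Streams: Achieving the $\ell_2$ Guarantee with Nearly One Word per Item}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the memory needed to find all items that occur at least $\epsilon\|f\|_2$ times in an insertion-only stream with count vector $f\in\mathbb{Z}^n$. The main finding is that $O(\epsilon^{-2}\log n\,(\log\log n)^3)$ bits suffice. For $\epsilon\ge n^{-\gamma}$ with $\gamma<1/2$, this is within a factor $(\log\log n)^3$ of the memory needed to write down the answer. The best previous algorithm, BPTree, uses $O(\epsilon^{-2}\log n\log(1/\epsilon))$ bits. When $\epsilon$ is polynomially small, that is no better than the $O(\epsilon^{-2}\log^2 n)$ bits of CountSketch, which are necessary if deletions are allowed. The saving comes from following many candidate items with $O(\log\log n)$ bits each. The candidates share a few full-precision counters through a partial zero forcing receiver, which cancels the strongest candidate in each short block of the stream and averages out the others. The algorithm works for every arrival order and needs no random oracle.
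\end{abstract}

\section{Introduction}

Finding the frequent items of a long sequence in one pass is a basic task in data stream processing. The $\ell_2$ version of the task asks for every item whose count is at least $\epsilon\|f\|_2$, where $f$ is the vector of counts of the $n$ possible items. There can be $\epsilon^{-2}$ such items, so about $\epsilon^{-2}$ words of $\Theta(\log n)$ bits are needed to name them. CountSketch \cite{CCF} uses $O(\epsilon^{-2}\log n)$ words, which is optimal if items can be deleted \cite{JST}. Without deletions, BPTree \cite{BPTree} uses $O(\epsilon^{-2}\log(1/\epsilon))$ words. To our knowledge it has remained open whether the factor $\log(1/\epsilon)$ is necessary. In particular, for $\epsilon=n^{-\gamma}$ with fixed $\gamma<1/2$, no improvement over CountSketch was known.

\subsection{Overview of Main Results}

We show that the factor $\log(1/\epsilon)$ can be replaced by $(\log\log n)^3$. More precisely, with
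\[
O\big((\epsilon^{-2}+\log^8 n)\,\log n\,(\log\log n)^3\big)
\]
bits one can estimate every count to within $\epsilon\|f\|_2$, at all times, with probability $1-1/\mathrm{poly}(n)$. Since BPTree covers $\epsilon^{-2}\le\log^8 n$, the memory needed for $\ell_2$ heavy hitters is now known up to a factor $(\log\log n)^3$ for all $\epsilon\ge n^{-\gamma}$. We do not remove this last factor.

Earlier algorithms pay the extra logarithm because they repeat an experiment that finds a given heavy item with constant probability, and each repetition costs $\epsilon^{-2}$ words. We keep the repetitions and make them cheap. We sample occurrences, and follow a sampled item for as long as it keeps recurring. A typical candidate is given only $O(\log\log n)$ bits, which is too few for its name or for an exact counter.

To shorten the name, each item is hashed to a random point in time and can become a candidate only near that point. The candidate's approximate age and a short signature then specify a small set of items, called a cell, in which it dominates. Its count can be read from a randomly signed sum over the cell. Such a sum still takes a full word, however, and in general it cannot be kept at low precision \cite{BGW}.

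To shorten the counter we use a shared sketch, whose cancellation step is modeled on the partial zero forcing receiver of Jindal, Andrews and Weber \cite{JAW}. They showed that a multi-antenna receiver in a wireless network should spend some of its degrees of freedom on cancelling the strongest interferers and the rest on array gain, because either use alone scales poorly. They also showed that the benefit is best spent on more simultaneous links, and not on a higher rate per link. We treat the cells as low-rate links that share a few full-precision counters. In each short block of the stream, at most one cell turns out to be strong, and it is cancelled exactly. The weak interference from the other cells averages out across blocks. Each candidate then needs only a low-precision running total.

\subsection{Related Work}

For the weaker $\ell_1$ guarantee, the algorithm of \cite{MG} uses $O(1/\epsilon)$ words, and the optimal number of bits was found in \cite{BDW}. For the $\ell_2$ guarantee, CountSieve \cite{BCIW} was the first to beat CountSketch on insertion-only streams, with $O(\epsilon^{-2}\log(1/\epsilon)\log\log n)$ words, and BPTree removed the $\log\log n$. Both hash the items into buckets and search for one dominant item per bucket. A more recent procedure for that search \cite{LNSW} also spends at least a word per bucket.

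Following a sampled item is the sample-and-hold method of \cite{EV}. Versions that drop unpromising candidates appear in \cite{BO,BKSV,JWZ}, and short signatures are used in \cite{BKSV} for frequency moments of order above three. The closest precedent for our short names is the algorithm in \cite{Needle} for detecting an item planted in an i.i.d.\ stream, which ties random subsets of the items to blocks of time. In contrast, we must allow any arrival order and a background of items of every frequency. This is what requires the shared counters and the multiscale construction below.

Among the tools we use, locating a dominant item bit by bit is standard \cite{CM}, and the stopping-time and covering arguments are classical \cite{Stein}. The principle of removing the largest components and averaging the rest is also familiar from trace estimation \cite{Hutch}.

\vspace{.2in}

Section \ref{sec:model} defines the problem and the receiver. Section \ref{sec:main} gives the algorithm and the main results. Section \ref{sec:ext} discusses other parameter ranges and update models, and Section \ref{sec:conc} concludes. Most of the lemmas are proved in the appendices.

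\section{System Model and Metrics}
\label{sec:model}

The input is a sequence of at most $n^c$ items from $\{1,\dots,n\}$, fixed in advance and read once. Here $c\ge1$ is a constant. We write $f_x$ for the number of occurrences of item $x$ read so far, and $\|\cdot\|$ for the Euclidean norm. All stored random seeds count as memory. Logarithms are to base two, $n$ is sufficiently large, and implied constants depend only on $c$. We let $L=\Theta(\log n)$ be a power of two large enough that all the polynomially bounded integers below are less than $2^L$.

We use one standard tool.

\begin{fact}[\cite{AMS,CCF}]\label{fact:sketch}
For every constant $c'$, an integer vector $u\in\mathbb{Z}^n$ with polynomially bounded entries can be maintained under updates in a randomized sketch of $O(L^2)$ bits, with the following property. For any fixed $u$ and $x$, the sketch gives estimates $\hat N$ and $\hat u_x$ such that $|\hat N-\|u\||\le\|u\|/20$ and $|\hat u_x-u_x|\le\|u\|/20$, except with probability $n^{-c'}$.
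\end{fact}

We make only polynomially many queries to such sketches, so a union bound covers all of them.

\subsection{Performance Metrics}

An algorithm solves the \emph{$\epsilon$-heavy hitters problem} if it outputs a set that contains every $x$ with $f_x\ge\epsilon\|f\|$ and no $x$ with $f_x<\epsilon\|f\|/2$. The cost of the algorithm is its memory in bits.

Most of the work concerns a version with a known threshold. We are given an integer $H\ge1$ and a power of two $A\ge L^8$, both polynomially bounded, and we are promised that $\|f\|^2\le AH^2$ throughout. The goal is to notice each item by its $H$-th occurrence. We do this with many independent copies of a small data structure called a \emph{scout}, which at any moment \emph{holds} some set of items. The figure of merit of a scout is the probability that it holds a given frequent item, divided by its memory. Storing one word per candidate gives a ratio of about $1/(AL)$, and we will reach $\Omega(1/(A\log^3L))$.

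\subsection{Receive Filters}

Let $\cG\subseteq\{0,1\}^b$ be a set of \emph{links}. During a block of time, link $g$ sends integer increments with total $y_g$. We wish to estimate all the totals using far fewer than $|\cG|$ counters.

\textbf{Partial Zero Forcing Receiver.} Draw two independent functions $\xi,\xi':\{0,1\}^b\to\{-1,1\}$, each with uniform and pairwise independent values. For every bit position $i$ and every $\tau\in\{0,1\}$, maintain
\begin{equation}
C_{i,\tau}=\sum_{g\in\cG:\,g_i=\tau}\xi(g)y_g,\qquad C'_{i,\tau}=\sum_{g\in\cG:\,g_i=\tau}\xi'(g)y_g .
\end{equation}
At the end of the block, let $g^*$ be the string whose $i$-th bit is a value $\tau$ maximizing $|C'_{i,\tau}|$. This is the receiver's guess of the strongest link. For $g\ne g^*$, let $i$ be the first position at which $g$ and $g^*$ differ, and for $g=g^*$ let $i=1$. The estimate is
\begin{equation}
\hat y_g=\xi(g)\,C_{i,g_i}.
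\end{equation}
Thus the filter for every other link is orthogonal to the channel of $g^*$, and the remaining links act as zero-mean noise.

\begin{lemma}\label{lem:pzf}
Let $R^2$ be the sum of the $y_g^2$ with one largest term left out. Then, for all $g\in\cG$,
\[
\E[\hat y_g]=y_g,\qquad \E[(\hat y_g-y_g)^2]\le(2b+1)R^2 .
\]
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:pzf}.
\end{IEEEproof}

\section{Main Results: Memory Scaling with Accuracy}
\label{sec:main}

The main result is the following.

\begin{theorem}\label{thm:main}
For every $\epsilon\in(0,1)$ there is a one-pass algorithm that uses
\[
O\big((\epsilon^{-2}+\log^8n)\log n\,(\log\log n)^3\big)
\]
bits and, with probability at least $1-n^{-c}$, maintains estimates $\hat f_x$ such that
\begin{equation}\label{eq:point}
0\le f_x-\hat f_x\le\epsilon\|f\|\qquad\text{for all $x$, at all times.}
\end{equation}
The same memory bound and success probability hold for the $\epsilon$-heavy hitters problem.
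\end{theorem}

We first construct a scout for given $A$ and $H$, then show that its counters are reliable, and then bound the probability that it holds an item. The theorem follows by letting the scouts vote.

\subsection{The Clock and the Scouts}

The position in the stream is a poor measure of time, because most of $\|f\|^2$ may arrive in a short stretch. We therefore give the updates increasing integer \emph{stamps}. For an interval $I$ of integers, $f_x(I)$ is the number of occurrences of $x$ stamped in $I$, and $f(I)$ is the vector of these counts. Let $T$ be the least power of two that is at least $4LAH^2$.

\begin{lemma}\label{lem:clock}
Using $O(L^3)$ bits, one can assign strictly increasing stamps in $[0,T)$ online so that, except with arbitrarily small polynomial probability,
\begin{equation}\label{eq:clock}
\|f(I)\|^2\le6|I|\qquad\text{for every interval $I$ whose length is a power of two.}
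\end{equation}
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:clock}.
\end{IEEEproof}
\vspace{2mm}

All scouts share this clock and use randomness independent of it. Until Section \ref{sec:vote} we fix a stamped stream satisfying (\ref{eq:clock}). Every prefix of the stream also satisfies (\ref{eq:clock}), so the results below apply at any moment, with counts referring to the prefix read so far.

A \emph{window} is an interval $V=[i2^h,(i+1)2^h)\subseteq[0,T)$. Its parent $\hat V$ is the window of twice the length that contains it, and $V$ is a child of $\hat V$. We define
\begin{equation}
e(V)=(i+2)2^h,\quad V^+=[i2^h,e(V)),\quad J(V)=[e(V),e(\hat V)),\quad \beta(V)=\frac{H|V|}{T}.
\end{equation}
We call $J(V)$ the \emph{stage} of $V$. It has length $|V|$ or $2|V|$, and $V^+$ and $J(V)$ are disjoint subsets of $\hat V^+$. The number $\beta(V)$ is the count that an item would have in $V$ if it had $H$ evenly spread occurrences. The parameters of a scout are
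\begin{equation}
\begin{gathered}
\rho=L^8/A,\qquad P=L^5,\qquad Z=L^{12},\qquad K=Z^{90},\qquad S=K^{10},\\
\theta=2^{-11},\qquad Q=\log(32P/\theta),\qquad k=2^{26}(Q+1)L^3 .
\end{gathered}
\end{equation}
The exponents are generous. What matters is that $\log S=O(\log L)$.

A scout draws three independent hash functions with uniform values:
\begin{itemize}
\item a \emph{ticket} $s(x)\in[0,T/\rho)$, which is 4-wise independent;
\item a \emph{signature} $g(x)\in\{0,1\}^{\log S}$, which is pairwise independent;
\item a sign $\sigma(x)\in\{-1,1\}$, which is 4-wise independent.
\end{itemize}
Let $D(V)=\{x:s(x)\in V\}$. The \emph{cell} $(V,g)$ consists of the items of $D(V)$ with signature $g$. For every window $V$ with $|V|\le T/4$, the scout acts as follows, where $\beta=\beta(V)$.

\textbf{1) Admission.} During $V^+$, the \emph{finder} of $V$ keeps a fresh sketch (Fact \ref{fact:sketch}) of the counts of the items in $D(V)$. It \emph{admits} the first item $x\in D(V)$ whose estimated count, just after an arrival of $x$, is at least $\max\{3P\beta/4,\hat N/2\}$. It stores the name of this item until time $e(V)$.

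\textbf{2) Measurement.} During the stage $J(V)$, the scout keeps \emph{records} for some of the cells $(V,g)$. A record has a \emph{counter} $v$ and an \emph{accumulator} $w$, with $w=0$ initially. The stage is cut into at most $2K$ \emph{blocks} of length $\max\{1,|V|/K\}$. Each block uses a fresh partial zero forcing receiver, whose links are the signatures of the present records of $V$. An occurrence of $x\in D(V)$ sends $\sigma(x)$ on link $g(x)$ if that link exists. At the end of the block, each record adds its estimate $\hat y_g$ to $w$, rounded to a multiple of $\beta/K^2$. The accumulator saturates at $\pm K\beta$.

\textbf{3) Promotion.} At time $e(V)$, the finder of $V$ stops and the stages of its children end. An admitted item $x$ offers the value $P\beta/2$ to the cell $(V,g(x))$. Each record $(V',g)$ of a child $V'$ offers $v+|w|$ to the cell $(V,g)$, and is removed. The largest offer to a cell is capped at $32P\beta$ and rounded down to a multiple of $\beta/K^2$. If the result $v$ is at least $\theta\beta$, a record with counter $v$ is \emph{created} for the cell. Its \emph{class} is $j=\lfloor\log(v/(\theta\beta))\rfloor\in\{0,\dots,Q\}$.

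\textbf{4) Deletion.} After all promotions due at a given time, each class is reduced to at most $k$ records by deleting those with the shortest windows first.

All actions due at or before time $t$ are performed, in order of time, before the update stamped $t$ is read. The scout \emph{holds} $x$ if a running finder stores $x$, or if a cell containing $x$ has a record.

A record of $V$ can be deleted only when a record of a window at least as long has just been created. This happens at a multiple of $|V|$. Hence the links never change within a block, and they can only disappear during a stage.

At any time, at most two finders and two stages are running for each window length. The finders take $O(L^3)$ bits and the receivers take $O(L^2\log L)$ bits. Given the clock, the window of a record is specified by its length and one more bit, so a record takes $O(\log L)$ bits. There are at most $(Q+1)k\le Z$ records. A scout therefore uses
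\begin{equation}\label{eq:mem}
O(L^3\log^3L)\ \text{bits}.
\end{equation}

\subsection{Reliable Counters with Partial Zero Forcing}

We begin with four elementary observations. First, choose $c'$ in Fact \ref{fact:sketch} so that, for any values of the hash functions, all finders of a scout have correct estimates except with probability $Z^{-10}$. A finder with correct estimates has two properties.
\begin{itemize}
\item[(F1)] It admits $x$ only if $f_x(V^+)>P\beta(V)/2$.
\item[(F2)] It admits $x\in D(V)$ if $f_x(V^+)\ge P\beta(V)$ and the counts in $V^+$ of the other items of $D(V)$ have norm at most $P\beta(V)/2$.
\end{itemize}
Indeed, let $u$ be the sketched vector. Admission implies $\hat u_x\ge0.475\|u\|$, so $u_x\ge0.89\hat u_x$, which gives (F1). In (F2), no other item can be admitted, by (F1). Once $u_x\ge P\beta(V)$, we have $\|u\|\le1.12u_x$, so $\hat u_x\ge0.94u_x$ and $\hat N/2\le0.59u_x$.

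Second, $\prob[x\in D(V)]=\rho|V|/T$ and $\rho T/H^2\le8L^9$. Thus (\ref{eq:clock}) gives, when $|I|$ is a power of two,
\begin{equation}\label{eq:mass}
\sum_x\prob[x\in D(V)]\,f_x(I)^2\le48L^9\beta(V)^2\,\frac{|I|}{|V|}.
\end{equation}
Third, taking $I=V^+$ in (\ref{eq:mass}) shows that few items of $D(V)$ have a significant count:
\begin{equation}\label{eq:few}
\sum_{x:\,f_x(V^+)\ge\theta\beta(V)/4}\prob[x\in D(V)]\le Z-1 .
\end{equation}
Fourth, every finite family of intervals has a subfamily with the same union that covers each point at most twice; any minimal subfamily with that union will do. Applying this to the intervals $V'^+$ gives, for every window $V$ and every $\alpha>0$,
\begin{equation}\label{eq:cover}
\Big|\bigcup\{V'\subseteq V:\ f_x(V'^+)\ge\alpha\beta(V')\}\Big|\le\frac{4T f_x(V^+)}{\alpha H}.
\end{equation}

We will need to condition on tickets. Call the ticket of $x$ \emph{mild} if $f_x(V^+)<32P\beta(V)$ for every window $V$ containing it. A conditioning is \emph{harmless for $V$} if it fixes the tickets of at most two items, at most one of these tickets lies in $V$, and any such ticket is mild. It is then harmless for all windows inside $V$.

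The \emph{leader} of a nonempty cell $(V,g)$ is an item of the cell with the largest count in $\hat V^+$, with ties broken by name. Call $V$ \emph{accurate} if, with $\beta=\beta(V)$:
\begin{itemize}
\item[(A1)] every item of $D(V)$ that is not a leader has count at most $\beta/Z$ in $\hat V^+$;
\item[(A2)] every record of $V$ that completes its stage has $\big||w|-f_x(J(V))\big|\le2\beta/Z$, where $x$ is the leader of its cell.
\end{itemize}
The next lemma says that the shared receiver is nearly as good as an exact counter for each leader.

\begin{lemma}\label{lem:acc}
Under a conditioning harmless for $V$, the window $V$ is accurate except with probability $Z^{-6}$.
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:acc}.
\end{IEEEproof}
\vspace{2mm}

A \emph{witness} for a record $(V,g)$ with counter $v$ is an item $x$ of that cell with $f_x(V^+)\ge v/2$. Call $V$ \emph{sound} if every record created for $V$ has a witness.

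\begin{lemma}\label{lem:sound}
Under a conditioning harmless for $V$, the window $V$ is sound except with probability $Z^{-5}$.
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:sound}.
\end{IEEEproof}
\vspace{2mm}

Cells grow with each promotion, so an item can end up in a record that another item started. We say that $x$ is \emph{captured} if, for some window $V$ containing $s(x)$, the record $(V,g(x))$ is created although no finder of a window $V'\subseteq V$ admitted $x$.

\begin{lemma}\label{lem:cap}
Condition on a value $s(x)<T$, and possibly on a mild ticket of one other item. Then $x$ is captured with probability at most $Z^{-4}$.
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:cap}.
\end{IEEEproof}

\subsection{The Probability of Holding an Item}

A frequent item may arrive in bursts, and the bursts may coincide with times when many records compete for memory. The classes deal with this. An item that is concentrated in a small part of time has a high class there, and few other items can reach that class.

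To make this precise, call $x$ \emph{$j$-eligible at $V$} if $f_x(V^+)\ge2^{j-1}\theta\beta(V)$ and $s(x)$ lies in a window $V'\subseteq V$ with $f_x(V'^+)\ge P\beta(V')/2$. Let $\lambda_j(V)$ be the expected number of such items. The \emph{competitors} of a window $U$ are the members of
\[
\cC(U)=\{V:\ |U|\le|V|\le T/4,\ J(V)\cap J(U)\ne\emptyset\}.
\]

\begin{lemma}\label{lem:good}
Each set $\cC(U)$ has at most $6L$ members. Suppose that the last update read, stamped $t^*$, is the $H$-th occurrence of $x^*$. Then at least $T/(8P)$ values of $s(x^*)$ are \emph{good} in the following sense. The ticket is mild and lies in a window $U_0$ with $f_{x^*}(U_0)\ge P\beta(U_0)$. Moreover, for every window $U\supseteq U_0$ with $e(U)\le t^*$, the count $\phi(U)$ of $x^*$ from the start of $U_0$ until $e(U)$ satisfies
\begin{itemize}
\item[(G1)] $\phi(U)\ge\beta(U)/16$;
\item[(G2)] $\sum_{V\in\cC(U)}\lambda_j(V)\le k/4$ for every class $j$ with $\phi(U)\le2^j\beta(U)$.
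\end{itemize}
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:good}.
\end{IEEEproof}
\vspace{2mm}

We can now separate frequent items from infrequent ones.

\begin{theorem}\label{thm:scout}
If $f_x\le H/1024$, a scout holds $x$ with probability at most $\rho/(64P)$. Just after the $H$-th occurrence of an item $x^*$, it holds $x^*$ with probability at least $\rho/(16P)$.
\end{theorem}
\begin{IEEEproof}
For the first claim,
\begin{align*}
\prob[x\text{ is held}]&\stackrel{(a)}{\le}\prob[x\text{ has been admitted}]+\prob[x\text{ is captured}]\\
&\stackrel{(b)}{\le}\rho\Big(\frac{8f_x}{PH}+Z^{-10}\Big)+\rho Z^{-4}\ \le\ \frac{\rho}{64P}.
\end{align*}
Here (a) follows from the definition of capture. Step (b) uses $\prob[s(x)<T]=\rho$, property (F1), the bound (\ref{eq:cover}) with $V=[0,T)$ and $\alpha=P/2$, and Lemma \ref{lem:cap}.

For the second claim, the ticket of $x^*$ is good with probability at least $\rho/(8P)$. We condition on a good ticket, which is harmless for every window, and show that $x^*$ is held with probability $1-o(1)$. Below, $U$ ranges over the at most $L$ windows containing $U_0$ with $e(U)\le t^*$, and $V$ ranges over their at most $6L^2$ competitors. Each of the following events has probability $1-o(1)$.
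\begin{enumerate}
\item All finders have correct estimates, and the finder of $U_0$ admits $x^*$. By (\ref{eq:mass}) and Markov's inequality, the norm condition in (F2) fails with probability at most $384L^9/P^2=384/L$.
\item Every $U$ is accurate and every $V$ is sound. This follows from Lemmas \ref{lem:acc} and \ref{lem:sound}.
\item No $V$ has a captured item $x\ne x^*$ with $x\in D(V)$ and $f_x(V^+)\ge\theta\beta(V)/2$. By (\ref{eq:few}) and Lemma \ref{lem:cap}, this fails with probability at most $6L^2Z^{-3}$.
\item For every $U$ and $j$ with $\phi(U)\le2^j\beta(U)$, there are at most $k/2$ pairs $(x,V)$ with $x\ne x^*$, $V\in\cC(U)$ and $x$ $j$-eligible at $V$. The contributions of different items to this number are pairwise independent and at most $L$, and their total mean is at most $k/4$ by (G2). Chebyshev's inequality bounds the failure probability by $4L/k$ for each $U$ and $j$, and $4L^2(Q+1)/k=o(1)$.
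\end{enumerate}
Assume that all four events occur. If $t^*<e(U_0)$, the finder of $U_0$ still stores $x^*$ and we are done. Otherwise, we show by induction on $U$ that the record $(U,g(x^*))$ is created and is not deleted, and that its counter satisfies
\begin{equation}\label{eq:ind}
v\ge\phi(U)/64-3\beta(U)/Z .
\end{equation}

\emph{Creation.} The offer to $(U_0,g(x^*))$ is $P\beta(U_0)/2$. This exceeds $\phi(U_0)/64$ because the ticket is mild. Now suppose the record of $U$ completes its stage, and let $\beta=\beta(U)$. Then $|w|\ge f_{x^*}(J(U))-2\beta/Z$. This is (A2) if $x^*$ is the leader, and otherwise the right side is negative by (A1). The offer to $\hat U$ is therefore at least $\phi(\hat U)/64-5\beta/Z$. The cap exceeds $\phi(\hat U)$ because the ticket is mild, and rounding loses less than $\beta/Z$. This proves (\ref{eq:ind}) for $\hat U$. By (G1), the right side of (\ref{eq:ind}) is at least $\theta\beta(U)$, so the record is created.

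\emph{Survival.} Let $j$ be the class of the record of $U$. Then $v<2^{j+1}\theta\beta(U)$, so (\ref{eq:ind}) gives $\phi(U)\le2^j\beta(U)$ and event 4 applies. The record can be deleted only if more than $k$ records of class $j$ belong to competitors of $U$. Each such record, at a window $V$, has a witness $x$ with $f_x(V^+)\ge2^{j-1}\theta\beta(V)$, and different records of $V$ have different witnesses. If $x\ne x^*$, then $x$ is not captured, so (F1) makes it $j$-eligible at $V$. The item $x^*$ is a witness at no more than $L$ windows. Hence there are at most $k/2+L\le k$ such records, and the record of $U$ survives.

For the largest $U$ we have $t^*\in J(U)$, so the scout holds $x^*$.
\end{IEEEproof}

\subsection{Upper Bound: Voting Among the Scouts}
\label{sec:vote}

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
If $\epsilon<1/n$, store $f$ exactly. Otherwise let $A$ be the least power of two that is at least $\max\{196\epsilon^{-2},L^8\}$.

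Suppose first that $H$ is known and $\|f\|^2\le AH^2$. Run the clock and $CLP/\rho=CA/L^2$ independent scouts, where $C$ is a large integer constant. By (\ref{eq:mem}), this takes $O(AL\log^3L)$ bits. After each update, \emph{announce} the arriving item if at least $CL/32$ scouts hold it. Given the clock, the scouts are independent. By Theorem \ref{thm:scout}, the expected number of votes is at least $CL/16$ at an item's $H$-th occurrence, and at most $CL/64$ while its count is at most $H/1024$. By the Chernoff bound and a union bound over the updates, every item is announced at its $H$-th occurrence, and none is announced with count at most $H/1024$, except with arbitrarily small polynomial probability.

To remove the assumption on the norm, keep an independent sketch of $f$ and let $\hat F=(\hat N/0.95)^2$, so that $\|f\|^2\le\hat F\le2\|f\|^2$. Assign an update to \emph{epoch} $r=\lceil\log F^*\rceil$, where $F^*$ is the largest value of $\hat F$ so far, including that update. During epoch $r$ we have $2^{r-2}<\|f\|^2\le2^r$. Let $\Delta_r=\sqrt{2^r/A}$. In each epoch, run a fresh copy of the above procedure on the updates of that epoch alone, with $H=\lceil\Delta_r\rceil$.

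Keep also a table of names with exact counters. An announced item enters the table if it is absent, and its occurrences are counted from that update on. Just before epoch $r$ begins, delete all entries with counter below $\Delta_r$. Let $\hat f_x$ be the counter of $x$, or zero if $x$ is absent.

At most $2^r/\Delta_r^2=A$ entries survive the deletion. At most $2^{20}A$ enter during the epoch, since each has count above $H/1024$. The table therefore takes $O(AL)$ bits. In epoch $r$, an item loses less than $\Delta_r$ through deletion, and at most $H-1<\Delta_r$ of its occurrences go uncounted. Hence, during epoch $r$,
\[
0\le f_x-\hat f_x\le\sum_{r'\le r}2\Delta_{r'}\le7\Delta_r\le14\|f\|/\sqrt A\le\epsilon\|f\| .
\]
A union bound over the $O(L)$ epochs gives (\ref{eq:point}). The algorithm halts if the clock or the table overflows, so the memory bound always holds.

For heavy hitters, run the algorithm with $\epsilon/4$ and output the items with $\hat f_x\ge2\epsilon\hat N/3$.
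\end{IEEEproof}

\subsection{Lower Bound: Naming the Answer}

For comparison we recall the standard counting bound. Let $r=\lfloor\epsilon^{-2}\rfloor\le n$, and consider streams of $r$ distinct items, each occurring once. The only correct output is the set of these items. If an algorithm succeeds with probability $2/3$, then some choice of its random bits succeeds on two thirds of these sets, and they must lead to distinct final states. The algorithm therefore uses at least
\begin{equation}\label{eq:lower}
\log\Big(\tfrac23\tbinom nr\Big)\ge r\log(n/r)-1
\end{equation}
bits. This is $\Omega(\epsilon^{-2}\log n)$ when $\epsilon\ge n^{-\gamma}$ for a fixed $\gamma<1/2$.

\subsection{Averaging v. Interference Cancellation}

As in \cite{JAW}, neither extreme of the receiver would serve. Cancelling every other link amounts to keeping an exact counter for each record, which restores the cost of one word per candidate. If no link is cancelled, an item that delivers $\beta(V)$ occurrences in one block adds an error of that size to every record that shares its counter. No amount of averaging repairs this.

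The two mechanisms work together because of the clock. A stage may contain many bursts, but once it is cut into enough blocks, two bursts from $D(V)$ are unlikely to fall in the same block. Cancelling one link per block then removes them all. The remaining interference is a sum of many small zero-mean terms, and the proof of Lemma \ref{lem:acc} shows that its variance falls as the blocks get shorter. Shorter blocks cost only $O(\log K)$ bits per record, so a polylogarithmic gain in accuracy costs $O(\log\log n)$ bits.

\section{Generalizations and Extensions of the Model}
\label{sec:ext}

We now consider large $\epsilon$ and other kinds of updates, and state what the result does not cover.

\subsection{The Whole Range of $\epsilon$}

The term $\log^8n$ in Theorem \ref{thm:main} matters only when $\epsilon^{-2}\le\log^8n$. BPTree \cite{BPTree} solves the $\epsilon$-heavy hitters problem with probability $2/3$ in $O(\epsilon^{-2}\log(2/\epsilon)\log n)$ bits, which in this range is $O(\epsilon^{-2}\log n\log\log n)$. Together with Theorem \ref{thm:main} and (\ref{eq:lower}), this gives the following.

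\begin{corollary}
For every $\epsilon\in(0,1)$, the $\epsilon$-heavy hitters problem on insertion-only streams can be solved with probability $2/3$ in $O(\epsilon^{-2}\log n\,(\log\log n)^3)$ bits. For $\epsilon\ge n^{-\gamma}$ with fixed $\gamma<1/2$, this is optimal up to a factor $O((\log\log n)^3)$.
\end{corollary}

\subsection{Effect of Weights and Deletions}

An update of positive integer weight can be processed as that many unit updates. Theorem \ref{thm:main} therefore holds for weighted streams of total weight at most $n^c$. Negative weights cannot be allowed, since heavy hitters then require $\Omega(\epsilon^{-2}\log^2n)$ bits \cite{JST}. The theorem thus separates the two models for polynomially small $\epsilon$. The absence of deletions is used in Lemma \ref{lem:clock}, and whenever a count in an interval is bounded by the count in a larger one.

\subsection{Remaining Gaps}

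The result is asymptotic. The constants are very large, and a direct implementation spends polynomial time per update. The error in (\ref{eq:point}) is relative to the whole norm, whereas CountSketch and BPTree also give an error relative to the norm with the largest counts removed. We have not proved that stronger form. Finally, of the three factors of $\log\log n$, one is the length of a record and two come from the classes. We do not know whether $O(\epsilon^{-2}\log n)$ bits are achievable.

\section{Conclusion}
\label{sec:conc}

On insertion-only streams, the $\ell_2$ heavy hitters can be found in little more memory than their names occupy, even when there are polynomially many of them. The logarithmic number of repetitions needed to find all of them does not have to be paid for in full words. A candidate can be named by its age and a short signature, and many candidates can share a few exact counters if the strongest one is cancelled and the others are averaged. As with receive antennas, the resource is better spent on following many weak signals at once than on measuring each one precisely.

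\appendices

\section{Proof of Lemma \ref{lem:pzf}}\label{app:pzf}

Let $g^1$ be a link of largest magnitude. We may assume $y_{g^1}\ne0$. The string $g^*$ is independent of $\xi$. Given $g^*$, the error $\hat y_g-y_g$ equals $\xi(g)\sum\xi(g')y_{g'}$, where the sum is over a set of links containing neither $g$ nor $g^*$. By pairwise independence it has mean zero and second moment at most $\sum_{g'\ne g^*}y_{g'}^2$. This sum equals $R^2$ if $g^*=g^1$, and is at most $R^2+y_{g^1}^2$ otherwise.

Fix a position $i$, and let $z_\tau$ be the contribution to $C'_{i,\tau}$ of the links other than $g^1$. The $i$-th bits of $g^*$ and $g^1$ can differ only if $|z_0|+|z_1|\ge|y_{g^1}|$. Since $\E[(|z_0|+|z_1|)^2]\le2R^2$, Markov's inequality and a union bound give $\prob[g^*\ne g^1]\le2bR^2/y_{g^1}^2$. The mean squared error is therefore at most $R^2+2bR^2$.

\section{Proof of Lemma \ref{lem:clock}}\label{app:clock}

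For each $0\le h<L$ we cut the stream into consecutive segments of level $h$. A segment of level $0$ is a single update. For $h\ge1$, we keep a fresh sketch of the current segment and close the segment after the first update at which $\hat N^2\ge2^h$. The clock starts at zero. Each update is stamped with the current value of the clock, which then advances by $2^h$ for every level $h$ whose segment closes. This takes $O(L^3)$ bits.

Assume that all estimates are correct. A closed segment of level $h$ has squared norm at least $2^{h-1}$. Because counts are nonnegative, the squared norms of disjoint segments add up to at most $\|f\|^2\le AH^2$. Each level therefore advances the clock by at most $2AH^2$, and all stamps are below $T$.

Every segment of level $h$ has norm at most $2^{h/2}/0.95+1$, and hence squared norm at most $6\cdot2^h$. Updates in different segments of level $h$ have stamps at least $2^h$ apart. An interval of length $2^h$ thus meets at most one such segment, which proves (\ref{eq:clock}) for $h<L$. For $h\ge L$ it follows from $\|f\|^2\le T\le2^h$.

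\section{Proof of Lemma \ref{lem:acc}}\label{app:acc}

Write $\beta=\beta(V)$, $\delta=\beta/K^2$ and $a_x=f_x(\hat V^+)^2$. An item with a fixed mild ticket in $V$ has $a_x\le(64P\beta)^2$. Any two items with unfixed tickets remain independent under the conditioning. By (\ref{eq:mass}),
\begin{equation}\label{eq:moments}
\E\Big[\sum_{x\in D(V)}a_x\Big]\le Z\beta^2,\qquad \E\Big[\sum_{x\ne x'\in D(V)}a_xa_{x'}\Big]\le Z^2\beta^4,
\end{equation}
where sums over pairs are over ordered pairs. We first establish three events that depend only on $s$, $g$ and $\sigma$. Each fails with probability at most $Z^{-7}$.

\emph{(i) Every item of $D(V)$ has count at most $Z^4\beta$ in $\hat V^+$.} This follows from (\ref{eq:moments}) and Markov's inequality.

\emph{(ii) In each block $W$ of the stage, at most one item of $D(V)$ has count above $\beta/Z^{20}$.} This is trivial if $|W|=1$. Otherwise, let $\mu_W$ be the expected sum of $f_x(W)^2$ over the items of $D(V)$ with unfixed tickets. By (\ref{eq:mass}), $\mu_W\le48L^9\beta^2/K$. Let $\nu_W$ be the squared count in $W$ of the item with a fixed ticket in $V$, or zero if there is none. Then $\sum_W\nu_W\le(64P\beta)^2$, and
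\[
\E\Big[\sum_W\sum_{x\ne x'\in D(V)}f_x(W)^2f_{x'}(W)^2\Big]\le\sum_W\mu_W(\mu_W+2\nu_W)\le\frac{Z^2\beta^4}{K}.
\]
The event therefore fails with probability at most $Z^{82}/K$.

\emph{(iii) In each cell $(V,g)$, the sum $r_g$ of $a_x$ over the non-leaders is at most $\delta^2$. Moreover, in each block $W$, the sum $N_{g,W}$ of $\sigma(x)f_x(W)$ over the non-leaders has magnitude at most $\delta$.} Since the leader has the largest $a_x$, the quantity $r_g^2$ is at most the sum of $a_xa_{x'}$ over pairs of distinct items in the cell. Two items share a signature with probability $1/S$, so (\ref{eq:moments}) gives $\E[\sum_gr_g^2]\le Z^2\beta^4/S$. The leaders do not depend on $\sigma$, and 4-wise independence gives $\E_\sigma[N_{g,W}^4]\le3r_g^2$. There are at most $2K$ blocks, so the event fails with probability at most
\[
\frac{(1+6K)Z^2\beta^4}{S\delta^4}=\frac{(1+6K)K^8Z^2}{K^{10}}\le Z^{-7}.
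\]

Fix hash functions for which (i)--(iii) hold. Then (A1) follows from (iii). Let $x_g$ be the leader of $(V,g)$. In block $W$, the total on link $g$ is
\[
y_g=\sigma(x_g)f_{x_g}(W)+N_{g,W}.
\]
By (ii) and (iii), all links but one have $|y_g|\le2\beta/Z^{20}$. The quantity $R^2$ of Lemma \ref{lem:pzf} for this block therefore satisfies $R_W^2\le(2\beta/Z^{20})\sum_g|y_g|$, with the sum over the present links. At most $Z$ links are ever present during the stage, so (i) gives
\[
\sum_WR_W^2\le\frac{2\beta}{Z^{20}}\cdot Z\cdot(Z^4\beta+2K\delta)\le\frac{4\beta^2}{Z^{15}} .
\]

The links of a block are determined before its receiver is drawn. By Lemma \ref{lem:pzf}, the partial sums of the errors $\hat y_g-y_g$ of a given record form a martingale. Its second moment is at most $(2\log S+1)\cdot4\beta^2/Z^{15}\le4\beta^2/Z^{14}$. By Doob's inequality and a union bound over the records, all these partial sums are at most $\beta/Z$ in magnitude, except with probability $4Z^{-11}$.

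In that case no accumulator saturates, by (i). At the end of the stage, $w$ differs from $\sigma(x_g)f_{x_g}(J(V))$ by at most $\beta/Z$ from the receiver, $2K\delta$ from the non-leaders, and $2K\delta$ from rounding. The total is at most $2\beta/Z$, which is (A2). The overall failure probability is at most $3Z^{-7}+4Z^{-11}\le Z^{-6}$.

\section{Proof of Lemma \ref{lem:sound}}\label{app:sound}

Let $d=Q+2$ and $\beta=\beta(V)$. There are at most $2^{d+1}\le L^6$ windows $V'\subseteq V$ with $|V'|\ge2^{-d}|V|$. Except with probability $L^6Z^{-6}+Z^{-10}\le Z^{-5}$, they are all accurate and all finders are correct. Assume this. Take a record $(V,g)$ with counter $v$, and let $x$ be the leader of its cell.

Trace the largest offers backwards from $V$ until we reach either an admission or a record at a window of length $2^{-d}|V|$. Capping and rounding only decrease a counter. So $v$ is at most a starting value plus the magnitudes of at most $d$ accumulators, which belong to cells contained in $(V,g)$.

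By (A2), the accumulator of a window $V'$ on this chain has magnitude at most $f_{x'}(J(V'))+\beta/Z$, where $x'$ is the leader of its cell. If $x'\ne x$, then $f_{x'}(J(V'))\le\beta/Z$ by (A1) for $V$. In either case the magnitude is at most $f_x(J(V'))+2\beta/Z$.

If the chain starts with an admission at $V'$, then (F1) and (A1) similarly bound the starting value by $f_x(V'^+)+\beta/Z$. Otherwise the starting value is at most the cap $32P\beta2^{-d}=\theta\beta/4$. The intervals that appear in these bounds are disjoint subsets of $V^+$. Hence
\[
v\le f_x(V^+)+\theta\beta/4+2(d+1)\beta/Z\le f_x(V^+)+\theta\beta/2 .
\]
Since $v\ge\theta\beta$, the item $x$ is a witness.

\section{Proof of Lemma \ref{lem:cap}}\label{app:cap}

Assume that all finders are correct and that $x$ is captured. Let $V$ be the shortest window containing $s(x)$ for which the record $(V,g(x))$ is created. No finder of a window inside $V$ admitted $x$. By minimality, the largest offer to this cell came either from the admission of another item at $V$, or from a record of the child $V'$ that does not contain $s(x)$.

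In the first case, apply (F1). In the second case, if $V'$ is sound, take a witness of that record. Either way we obtain an item $x'\ne x$ with
\[
x'\in D(V),\qquad g(x')=g(x),\qquad f_{x'}(V^+)\ge\theta\beta(V)/4 .
\]
For a fixed $V$, such an item exists with probability at most $Z/S$. This follows from (\ref{eq:few}), allowing one more item for the other fixed ticket. The conditioning is harmless for $V'$, so $V'$ fails to be sound with probability at most $Z^{-5}$. At most $L$ windows contain $s(x)$, and so the probability of capture is at most $Z^{-10}+L(Z/S+Z^{-5})\le Z^{-4}$.

\section{Proof of Lemma \ref{lem:good}}\label{app:good}

For a window $V$ with left endpoint $l$, let $N(V)=[l-2|V|,l+4|V|)$. We claim that
\begin{equation}\label{eq:near}
U^+\subseteq N(V)\qquad\text{for all }V\in\cC(U).
\end{equation}
Indeed, a point $t\in J(U)\cap J(V)$ lies in $[l+2|V|,l+4|V|)$, and $U^+\subseteq(t-4|U|,t)$. Each point belongs to $N(V)$ for at most six windows of each length, so $|\cC(U)|\le6L$.

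\emph{Average load.} By (\ref{eq:cover}) with $\alpha=P/2$,
\[
\lambda_j(V)\le\frac{8\rho}{PH}\sum_xf_x(V^+)\,\mathbf 1\{f_x\ge2^{j-1}\theta\beta(V)\}.
\]
For each window length, the counts $f_x(V^+)$ add up to at most $2f_x$. The lengths for which the indicator equals one add up to at most $4\cdot2^{-j}Tf_x/(\theta H)$. Therefore
\[
\sum_V|V|\lambda_j(V)\le\frac{64\cdot2^{-j}\rho T\|f\|^2}{\theta PH^2}\le\frac{64\cdot2^{-j}TL^3}{\theta}.
\]
Let $O_j$ be the set of times $t$ with $\sum_{V:\,t\in N(V)}\lambda_j(V)>k/4$. Since $|N(V)|=6|V|$,
\begin{equation}\label{eq:over}
|O_j|\le\frac{1536\cdot2^{-j}TL^3}{\theta k}.
\end{equation}

\emph{Packets.} Call a maximal window $U_0$ with $f_{x^*}(U_0)\ge P\beta(U_0)$ a \emph{packet}. Because $T\ge PH$, a window of length one that contains an occurrence of $x^*$ satisfies this inequality. The window $[0,T)$ does not. So the packets are disjoint, they contain all $H$ occurrences, and maximality gives
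\[
P\beta(U_0)\le f_{x^*}(U_0)<2P\beta(U_0).
\]
In particular, their total length exceeds $T/(2P)$.

For a packet $U_0$ and a window $U\supseteq U_0$ with $e(U)\le t^*$, let $I$ be the interval from the start of $U_0$ until $e(U)$. Then $U_0\subseteq I\subseteq U^+\subseteq[0,T)$ and $f_{x^*}(I)=\phi(U)$. Also $|I|\ge|U|$, so $\beta(U)\le H|I|/T$.

If (G1) fails, then $f_{x^*}(I)<H|I|/(16T)$. Choose a subfamily of all such intervals that has the same union and covers each point at most twice. Its total length is at most $2T$. The packets at which (G1) fails therefore contain at most $H/8$ occurrences.

If (G2) fails for class $j$, then $f_{x^*}(I)\le2^jH|I|/T$, and $I\subseteq O_j$ by (\ref{eq:near}). The same covering argument and (\ref{eq:over}) show that the packets at which (G2) fails contain at most
\[
\sum_{j=0}^Q\frac{2^jH}{T}\cdot2|O_j|\le\frac{3072(Q+1)HL^3}{\theta k}\le\frac H8
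\]
occurrences.

The packets of these two kinds contain at most $H/4$ occurrences, so their total length is at most $T/(4P)$. By (\ref{eq:cover}) with $V=[0,T)$ and $\alpha=32P$, at most $T/(8P)$ tickets are not mild. At least
\[
\frac{T}{2P}-\frac{T}{4P}-\frac{T}{8P}=\frac{T}{8P}
\]
good tickets remain.

\end{document}
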